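# Up-right matching and isotonic matrices: limit constants via the Lamperti transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximum of planar white noise over lower sets controls two classical quantities. One is the number $U_n$ of points left over in a largest up-right matching of $n$ random signed points, known since the 1980s up to a constant factor. The other is the statistical dimension $\delta(n,n)$ of the cone of $n\times n$ isotonic matrices, known to lie between the orders $\ln^2n$ and $\ln^8n$. We prove that there is a constant $0<\kappa<\infty$ such that $U_n\sim2^{1/4}\kappa\sqrt n\,\ln^{3/4}n$ almost surely and $\delta(n,n)\sim\frac4{35}\kappa^2\ln^{7/2}n$. Rectangular matrices of any proportions are also covered. Both proofs use the two-parameter self-similarity of the Brownian sheet. The factor $4/35$ comes from an integral over the image of the matrix in Lamperti coordinates.

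## 1. Introduction

A *lower set* of a rectangle is a subset that contains, with each of its points, all points of the rectangle below it and to its left. On the lattice these sets are the Young diagrams. The maximum of a random noise over lower sets appears in two well-known problems.

In the *up-right matching* problem, $n$ independent uniform points of the unit square receive independent fair signs. A minus may be paired with a plus lying above it and to its right. Let $U_n$ be the number of unpaired points in a largest matching. Karp, Luby and Marchetti-Spaccamela [9] introduced this quantity in the analysis of bin packing. Its order is
$$c\sqrt n\,\ln^{3/4}n\le EU_n\le C\sqrt n\,\ln^{3/4}n,\qquad n\ge2. \tag{1.1}$$
The lower bound is due to Shor [15], and the upper bound to Leighton and Shor [10] and Rhee and Talagrand [13]. The later proofs [7, 16] also lose a constant factor.

A matrix is *isotonic* if it is nondecreasing in both indices. Let $\Pi$ be the Euclidean projection onto the cone of $n_1\times n_2$ isotonic matrices, and let $Z$ have independent standard normal entries. The *statistical dimension* [2] of the cone is $\delta(n_1,n_2)=E\|\Pi Z\|^2$. It is the risk of isotonic regression at a constant signal, and it governs the risk at piecewise constant signals. While $\delta(1,n)$ is the $n$-th harmonic number, for square matrices the known bounds are
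$$c\ln^2n\le\delta(n,n)\le C\ln^8n. \tag{1.2}$$
The upper bound was proved by Chatterjee, Guntuboyina and Sen [6] and is still the one used in applications [14]. The lower bound is due to Han, Wang, Chatterjee and Samworth [8].

This leaves two questions, both open as far as we know. Does $EU_n/(\sqrt n\ln^{3/4}n)$ converge? What is the true growth of $\delta(n,n)$?

Molchan [11] answered questions of this type for the persistence probability of the Brownian sheet, and we borrow two ideas from that work. First, the sheet is self-similar in each coordinate separately, so the Lamperti transform (logarithmic coordinates and normalized amplitude) makes it homogeneous. The asymptotics can then be collected tile by tile, and the shape of the region gives an explicit factor. Second, when each of two figures can serve as a tile for the other, their upper and lower limits must coincide. Our two figures are the class of increasing paths and an ellipsoid of functions. Gaussian concentration replaces Slepian's lemma.

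Other ingredients also have predecessors. Refining a path scale by scale goes back to [10, 15], and ellipsoids entered the subject in [7, 16]. The closest sharp result is that of Otto, Palmieri and Wagner [12]. They proved that the minimal energy of a curve with quadratic stiffness in a Brownian potential has a deterministic leading term. The first relation in (2.3) below is a variant of their theorem, although we do not use that theorem.

Below we answer both questions and show that the two answers involve the same constant.

## 2. Results

We use the following notation. The letters $c,C$ denote positive absolute constants, $a\sim b$ means $a/b\to1$, and $[p]=\{1,\dots,p\}$. The site $(x,y)$ lies in column $x$ and row $y$, and rows are numbered upward. A *diagram* is a lower set, possibly empty, of a lattice rectangle. The sum of $Z$ over $L$ is $Z(L)$. Put
$$G(p,q)=E\max\{Z(L):L\text{ is a diagram in }[p]\times[q]\},\qquad g(p)=G(p,p)/p.$$

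A random variable $M$ is *$\sigma$-concentrated* if $Ee^{\lambda(M-EM)}\le e^{\lambda^2\sigma^2/2}$ for all real $\lambda$. The maximum of finitely many centered jointly Gaussian variables with variances at most $\sigma^2$ has this property. So does a function of $k$ independent variables that changes by at most 2 when one of them is changed, with $\sigma^2=k$; see [4, Ch. 5, 6]. For $\sigma$-concentrated $M_1,\dots,M_N$ with arbitrary dependence, the union bound gives
$$E\max_i|M_i-EM_i|^2\le C\sigma^2\ln(2N). \tag{2.1}$$

### 2.1 The limit constant for lower sets

Let $u$ be a continuous piecewise linear function on $[0,1]$ with $u(0)=u(1)=0$. Let $B(u)$ be the signed white noise mass between its graph and the axis. Thus $B$ is centered Gaussian, $B(0)=0$, and
$$E(B(u)-B(v))^2=\|u-v\|_{L_1},\qquad \{B(su)\}_u=_{law}\{\sqrt s\,B(u)\}_u,\quad s>0. \tag{2.2}$$
Write $D(u)=\frac12\int_0^1u'^2$. For $K\ge2$, let $\mathcal E_K$ be the ellipsoid of those $u$ that are linear between the points $i/K$ and satisfy $D(u)\le1$. Using a version of $B$ continuous on $\mathcal E_K$, put
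$$w(K)=E\max_{u\in\mathcal E_K}B(u).$$

**Theorem 1.** There is a constant $0<\kappa<\infty$ such that
$$w(K)\sim\kappa\ln^{3/4}K,\qquad G(p,q)\sim\kappa\sqrt{pq}\,\ln^{3/4}(p\wedge q) \tag{2.3}$$
as $K\to\infty$ and $p\wedge q\to\infty$. Moreover, almost surely and in mean,
$$\frac{U_n}{\sqrt n\,\ln^{3/4}n}\to2^{1/4}\kappa. \tag{2.4}$$

The theorem follows from three statements proved in Section 3. In the first, an increasing path is cut into pieces controlled by rescaled ellipsoids. In the second, such a path is assembled from rescaled elements of an ellipsoid.

**Proposition 2.** For integers $J\ge1$ and $K,p\ge2$ with $2p\le K^J$,
$$g(p)\le(J^{3/4}+2+2Jp^{-1/4})\,w(K)+CJ\sqrt{\ln p}.$$

**Proposition 3.** For every $K\ge2$,
$$\liminf_{p\to\infty}\frac{g(p)}{\ln^{3/4}p}\ge\frac{w(K)-C\sqrt{\ln K}}{\ln^{3/4}K}.$$

**Proposition 4.**

(a) For all $q\ge p\ge1$, $\ |G(p,q)/\sqrt{pq}-g(p)|\le C$.

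(b) Fix $0<\varepsilon<1/4$ and let $p=\lfloor n^{1/2-\varepsilon}\rfloor$. As $n\to\infty$,
$$(1-o(1))\,g(p)\le\frac{EU_n}{2\sqrt n}\le(1+o(1))\,g(p)+C(\varepsilon\ln n)^{3/4}.$$

**Proof of Theorem 1.**

Let $g^\pm,w^\pm\in[0,\infty]$ be the upper and lower limits of $g(p)/\ln^{3/4}p$ and $w(K)/\ln^{3/4}K$. Proposition 3 gives $w^+\le g^-$.

Fix $J$. Apply Proposition 2 first with $K=\lceil(2p)^{1/J}\rceil$, $p\to\infty$, and then with $p=\lfloor K^J/2\rfloor$, $K\to\infty$. This gives
$$g^+\le(1+2J^{-3/4})w^+,\qquad g^-\le(1+2J^{-3/4})w^-.$$
Letting $J\to\infty$, we obtain
$$g^+\le w^+\le g^-\le w^-.$$
Hence all four limits have a common value $\kappa\in[0,\infty]$.

By Proposition 4(b) with $\varepsilon\to0$, the ratio $EU_n/(\sqrt n\ln^{3/4}n)$ tends to $2\cdot2^{-3/4}\kappa$. Now (1.1) shows that $0<\kappa<\infty$, and Proposition 4(a) completes (2.3).

Changing one signed point changes $U_n$ by at most 2. Therefore, for $\eta>0$,
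$$P(|U_n-EU_n|>\eta\sqrt n\ln^{3/4}n)\le2\exp(-\tfrac12\eta^2\ln^{3/2}n).$$
This bound gives convergence in mean. It is also summable in $n$, which gives almost sure convergence. ∎

### 2.2 The statistical dimension of the isotonic cone

In logarithmic coordinates the matrix occupies the rectangle $[0,\ln n_1]\times[0,\ln n_2]$. A small square at the point $(s,t)$ represents a block of the matrix. After normalization, the maximum of the noise over the diagrams of this block is about $\kappa(s\wedge t)^{3/4}$. This leads to the weighted area
$$\Lambda(n_1,n_2)=\int_0^{\ln n_1}\!\!\int_0^{\ln n_2}(s\wedge t)^{3/2}\,dt\,ds.$$

**Theorem 5.** Let $n_2\ge n_1\to\infty$. With the constant $\kappa$ of Theorem 1,
$$\delta(n_1,n_2)\sim\frac{\kappa^2}2\Lambda(n_1,n_2)=\frac{\kappa^2}{35}\,(7\ln n_2-3\ln n_1)\ln^{5/2}n_1. \tag{2.5}$$
In particular, $\delta(n,n)\sim\frac4{35}\kappa^2\ln^{7/2}n$.

The upper bound needs an inequality for a single tile. Put
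$$\beta(k)=\sup\{G(p,q)/\sqrt{pq}:p\wedge q\le k\}.$$
By Theorem 1 and Proposition 4(a), $\beta$ is finite and nondecreasing, and $\beta(k)\sim\kappa\ln^{3/4}k$.

**Proposition 6.** For a function $f$ on $[p]\times[q]$, let $f_S,f_N,f_W,f_E$ be its averages over the bottom row, top row, left column and right column. There is a random variable $\xi\ge0$ with $E\xi^2\le C\ln(2(p\wedge q))$ such that, for all $f\ge0$ nonincreasing in both indices,
$$\frac{\langle Z,f\rangle}{\sqrt{pq}}\le\frac{\beta(p\wedge q)}2(f_S-f_N+f_W-f_E)+\xi\max f. \tag{2.6}$$

This is also proved in Section 3.

**Proof of Theorem 5.**

*Step 1: reduction to one corner, and the tiling.* For a closed convex cone $\mathcal C$,
$$\|\Pi_{\mathcal C}Z\|^2=\max_{f\in\mathcal C}\,(2\langle Z,f\rangle-\|f\|^2),\qquad\|\Pi_{\mathcal C}Z\|=\max_{f\in\mathcal C,\ \|f\|\le1}\langle Z,f\rangle.$$
Let $\mathcal C$ be the cone of nonnegative nonincreasing matrices and $\mathcal C'$ the cone of nonnegative nondecreasing ones. By symmetry they have the same statistical dimension $\delta_0$.

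An isotonic $f$ has positive part in $\mathcal C'$ and negative part in $\mathcal C$, and these parts are orthogonal. Conversely, if $f_1\in\mathcal C'$ and $f_2\in\mathcal C$, then $f_1-f_2$ is isotonic and $\|f_1-f_2\|^2\le\|f_1\|^2+\|f_2\|^2$. Hence
$$\|\Pi Z\|^2=\|\Pi_{\mathcal C'}Z\|^2+\|\Pi_{\mathcal C}(-Z)\|^2,$$
and $\delta=2\delta_0$. Extending elements of $\mathcal C$ by zero shows that $\delta_0$ is nondecreasing in $n_1$ and $n_2$. We must prove that $\delta_0\sim\kappa^2\Lambda/4$.

Fix $0<\varepsilon<\ln2$. For $i,j\ge0$ put
$$p_i=\lceil e^{\varepsilon i}\rceil,\qquad x_i=\sum_{k<i}p_k,\qquad Q_{ij}=(x_i,x_{i+1}]\times(x_j,x_{j+1}],\qquad m_{ij}=i\wedge j.$$
Then $p_0=1$, $p_i\le p_{i+1}\le2p_i$, and $\ln x_i=\varepsilon i+O_\varepsilon(1)$ for $i\ge1$.

A bounded change of $\ln n_1$ and $\ln n_2$ multiplies $\Lambda$ by $1+o(1)$. By monotonicity we may therefore assume that $n_1=x_I$ and $n_2=x_{I'}$. All sums below run over $0\le i<I$, $0\le j<I'$. We have
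$$S:=\sum m_{ij}^{3/2}\sim\varepsilon^{-7/2}\Lambda,\qquad II'=o(S).$$
Consequently, if an array $t_{ij}$ is bounded on each set $\{m_{ij}\le m\}$ and $t_{ij}/m_{ij}^{3/2}\to t$ as $m_{ij}\to\infty$, then
$$\sum t_{ij}=(t+o(1))S. \tag{2.7}$$

*Step 2: the lower bound.* The array
$$\varphi_{ij}=(m_{ij}+2/\varepsilon)^{3/4}e^{-\varepsilon(i+j)/2}$$
decreases in each index. Put $\varphi'_{ij}=\max(\varphi_{i+1,j},\varphi_{i,j+1})$, so that $\varphi'_{ij}/\varphi_{ij}\to e^{-\varepsilon/2}$ as $m_{ij}\to\infty$.

In each tile $Q_{ij}$ choose a diagram maximizing $Z(L)$. Let $f=\varphi_{ij}$ on this diagram and $f=\varphi'_{ij}$ on the rest of the tile. Then $f\in\mathcal C$. By (2.3) and (2.7),
$$E\langle Z,f\rangle=\sum(\varphi_{ij}-\varphi'_{ij})G(p_i,p_j)\sim(1-e^{-\varepsilon/2})\kappa\varepsilon^{3/4}S.$$
We also have the deterministic bound $\|f\|^2\le\sum\varphi_{ij}^2p_ip_j\sim S$. Since $\langle Z,f\rangle\le\|\Pi_{\mathcal C}Z\|\,\|f\|$, it follows that
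$$\delta_0\ge(1+o(1))\Big(\frac{1-e^{-\varepsilon/2}}\varepsilon\Big)^2\kappa^2\Lambda. \tag{2.8}$$

*Step 3: the upper bound.* Let $f\in\mathcal C$ and $\|f\|\le1$. Denote by $\bar f_{ij}$ the average of $f$ over $Q_{ij}$. The array
$$y_{ij}=\sqrt{p_ip_j}\,\bar f_{ij}$$
is a discrete Lamperti transform of $f$, and $\sum y_{ij}^2\le1$. We apply (2.6) in every tile and add the results. Write $\xi_{ij}$ for the corresponding variables, and put $\omega_{ij}=\beta(p_i\wedge p_j)\sqrt{p_ip_j}$. This array is nondecreasing in both indices.

Let $s_{ij}$ be the average of $f$ over the bottom row of $Q_{ij}$, with $s_{iI'}=0$. The average over the top row of $Q_{ij}$ is at least $s_{i,j+1}$. Also $s_{i,j+1}\le\bar f_{ij}$, and $s_{i0}=\bar f_{i0}$ because $p_0=1$. Summation by parts bounds the vertical terms:
$$\sum_j\omega_{ij}(s_{ij}-s_{i,j+1})\le\omega_{i0}\bar f_{i0}+\sum_j(\omega_{i,j+1}-\omega_{ij})\bar f_{ij}.$$
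The horizontal terms are bounded in the same way.

For the remaining terms put $i^-=\max(i-1,0)$. Monotonicity of $f$ gives
$$\sqrt{p_ip_j}\,\max_{Q_{ij}}f\le\sqrt{p_ip_j}\,\bar f_{i^-j^-}\le2y_{i^-j^-}.$$
Altogether,
$$\langle Z,f\rangle\le\sum c_{ij}y_{ij}+2\sum\xi_{ij}y_{i^-j^-},$$
where
$$c_{ij}=\frac{\omega_{i+1,j}+\omega_{i,j+1}-2\omega_{ij}+\omega_{ij}(1_{i=0}+1_{j=0})}{2\sqrt{p_ip_j}}.$$
Each pair of indices occurs at most four times as $(i^-,j^-)$. The Cauchy–Schwarz and Minkowski inequalities therefore give
$$\sqrt{\delta_0}\le\Big(\sum c_{ij}^2\Big)^{1/2}+4\Big(\sum E\xi_{ij}^2\Big)^{1/2}.$$

Here $E\xi_{ij}^2\le C(1+m_{ij})$. The $c_{ij}$ are bounded when $m_{ij}$ is bounded, and $c_{ij}\sim(e^{\varepsilon/2}-1)\kappa(\varepsilon m_{ij})^{3/4}$ as $m_{ij}\to\infty$. By (2.7),
$$\delta_0\le(1+o(1))\Big(\frac{e^{\varepsilon/2}-1}\varepsilon\Big)^2\kappa^2\Lambda. \tag{2.9}$$

Letting $\varepsilon\to0$ in (2.8) and (2.9) gives $\delta_0\sim\kappa^2\Lambda/4$. Direct integration gives $\Lambda=\frac25\ln^{5/2}n_1\,\ln n_2-\frac6{35}\ln^{7/2}n_1$, and (2.5) follows. ∎

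## 3. Propositions: proofs

Let $W$ be white noise on the unit square. A *chain* is a sequence of points of the square that is nondecreasing in both coordinates; repetitions are allowed. We identify it with a polygonal line and call its segments *links*.

For a link $e$ with increments $\Delta x,\Delta y$, put $\ell(e)=\sqrt{\Delta x\Delta y}$. Let $\Phi(e)$ be the $W$-mass of the trapezoid between $e$ and the horizontal axis. Extend $\ell$ and $\Phi$ additively to chains. By the Cauchy–Schwarz inequality, deleting an inner vertex does not decrease $\ell$.

After a reflection, diagrams are the regions under up-right lattice paths. Thus
$$g(p)=E\max_\pi\Phi(\pi),$$
where $\pi$ runs over such paths from $(0,0)$ to $(1,1)$ on the grid of step $1/p$.

Let $e$ start at $z$ and have $\ell(e)>0$. For a piecewise linear $h$ with $h(0)=h(1)=0$ and $|h'|\le1$, let $e[h]$ be the image of the graph of $h$ under the map
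$$(t,s)\mapsto z+((t-s)\Delta x,\ (t+s)\Delta y).$$
The lines $e[h]$ are exactly the chains joining the ends of $e$. The map multiplies areas by $2\ell(e)^2$. Hence
$$\{\Phi(e[h])-\Phi(e)\}_h=_{law}\{\sqrt2\,\ell(e)B(h)\}_h,\qquad\ell(e[h])=\ell(e)\int_0^1\sqrt{1-h'^2}. \tag{3.1}$$
This is the form in which we use two-parameter self-similarity: all links are equivalent, whatever their slope.

**Proof of Proposition 2.**

Write $w=w(K)$. Let $e$ be a link with ends on the grid and $\ell(e)>0$, and let $r\in\{1/p,2/p,\dots,1\}$. Consider the chains $\pi$ with $K$ links and vertices on the grid that join the ends of $e$ and satisfy $\ell(\pi)\ge(1-r)\ell(e)$. There are at most $(p+1)^{2K}$ of them. Let $M(e,r)$ be the maximum of $(\Phi(\pi)-\Phi(e))/\ell(e)$ over these chains.

Write such a chain as $e[h]$, and let $\bar h$ interpolate $h$ linearly at the points $i/K$. Since $\sqrt{1-s}\le1-s/2$, relation (3.1) gives
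$$D(\bar h)\le D(h)\le r.$$
So $\bar h\in\sqrt r\,\mathcal E_K$, and $E\max B(\bar h)\le r^{1/4}w$ by (2.2). Each difference $B(h)-B(\bar h)$ has variance at most $1/K$. By (2.1), the expected maximum of these differences is at most $C\sqrt{\ln p}$. Therefore
$$EM(e,r)\le\sqrt2\,r^{1/4}w+C\sqrt{\ln p}.$$

The variables $M(e,r)$ are 1-concentrated, and there are at most $(p+1)^5$ of them. By (2.1) there is $\zeta\ge0$ with $E\zeta\le C\sqrt{\ln p}$ such that $M(e,r)\le\sqrt2r^{1/4}w+\zeta$ for all $e$ and $r$.

Now take any grid chain $\pi$ with $K$ links, and let $e$ join its ends. Rounding $1-\ell(\pi)/\ell(e)$ up to an admissible $r$, we obtain
$$\Phi(\pi)-\Phi(e)\le\sqrt2\,w\,\ell(e)^{3/4}(\ell(e)-\ell(\pi))^{1/4}+(\zeta+2wp^{-1/4})\ell(e). \tag{3.2}$$
If $\ell(e)=0$, both sides vanish.

Take an up-right lattice path and repeat its last vertex until it has $K^J$ links. For $0\le j\le J$, let $\pi_j$ be the chain formed by every $K^j$-th vertex. Then $\pi_0$ is the path and $\pi_J$ is the diagonal. The numbers $l_j=\ell(\pi_j)$ satisfy $0=l_0\le\dots\le l_J=1$. Put $d_j=l_{j+1}-l_j$.

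Summing (3.2) over the links of $\pi_{j+1}$ and using Hölder's inequality, we get
$$\Phi(\pi_j)-\Phi(\pi_{j+1})\le\sqrt2\,w\,l_{j+1}^{3/4}d_j^{1/4}+\zeta+2wp^{-1/4}.$$
Since $l_{j+1}^{3/4}\le l_j^{3/4}+d_j^{3/4}$ and $\sum l_j^3d_j\le\int_0^1l^3dl=1/4$,
$$\sum_{j<J}l_{j+1}^{3/4}d_j^{1/4}\le\sum_{j<J}(l_j^3d_j)^{1/4}+1\le J^{3/4}/\sqrt2+1.$$
Thus every path satisfies
$$\Phi(\pi_0)\le\Phi(\pi_J)+(J^{3/4}+2+2Jp^{-1/4})w+J\zeta.$$
The right side does not depend on the path, and $E\Phi(\pi_J)=0$. ∎

**Proof of Proposition 3.**

*Step 1: a finite subset of the ellipsoid.* Every $v\in\mathcal E_K$ satisfies $|v|\le1$ and $v'^2\le2K$. Let $\mathcal V$ be a maximal subset of $\mathcal E_K$ that is $K^{-2}$-separated in the uniform norm. Then $|\mathcal V|\le(3K^2)^K$.

The canonical metric $\rho$ of $B$ satisfies $\rho(u,v)\le\|u-v\|_\infty^{1/2}$. So $\mathcal E_K$ is covered by $(3/s^2)^K$ balls of $\rho$-radius $s\le1$. Dudley's bound for the modulus of continuity [1, Sec. 1.3] gives
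$$E\sup_{\rho(u,v)\le1/K}(B(u)-B(v))\le C\int_0^{1/K}\sqrt{K\ln(3/s^2)}\,ds\le C.$$
Hence $w':=E\max_{\mathcal V}B\ge w(K)-C$. Also $w'\ge0$.

*Step 2: deterministic families of chains.* Fix $K$ and $0<\varepsilon<1$, and let $p\to\infty$. Put
$$J=\lfloor\ln p/\ln K\rfloor,\qquad J'=\lfloor(1-\varepsilon)J\rfloor,\qquad r_j=\frac1{4(J-j)},\quad0\le j<J'.$$
For large $p$ we have $2Kr_j<1$, so the functions $\sqrt{r_j}\,v$, $v\in\mathcal V$, have slopes less than 1 in absolute value.

Let $\mathcal P_0$ consist of the diagonal. Let $\mathcal P_{j+1}$ consist of all chains obtained from a chain of $\mathcal P_j$ by replacing each link $e$ with the $K$ links of $e[\sqrt{r_j}\,v_e]$, where $v_e\in\mathcal V$. A chain in $\mathcal P_j$ has $K^j$ links, each with $0<\ell(e)\le K^{-j}$. Moreover,
$$\ln(2|\mathcal P_j|)\le\ln2+\frac{K^j-1}{K-1}\ln|\mathcal V|\le CK^j\ln K. \tag{3.3}$$

Use (3.1) and the inequality $\sqrt{1-s}\ge1-s(1+s)/2$ on $[0,1]$. For every $\pi\in\mathcal P_j$, uniformly in $j\le J'$, we get
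$$\ell(\pi)\ge\prod_{i<j}(1-r_i-2Kr_i^2)=(1+o(1))(1-j/J)^{1/4}. \tag{3.4}$$

*Step 3: the gain from one refinement.* For a fixed $\pi\in\mathcal P_j$, $j<J'$, put
$$T_j(\pi)=\sum_{e\in\pi}\max_{v\in\mathcal V}\big(\Phi(e[\sqrt{r_j}\,v])-\Phi(e)\big).$$
By (2.2), (3.1) and (3.4),
$$ET_j(\pi)=\sqrt2\,r_j^{1/4}w'\ell(\pi)\ge(1+o(1))J^{-1/4}w'.$$

The rectangles spanned by the links of $\pi$ have disjoint interiors. Therefore $T_j(\pi)$ is a maximum of centered Gaussian variables with variances at most
$$\sum_e2\ell(e)^2\sqrt{r_j}\le2\sqrt{r_j}\,K^{-j}.$$
In (2.1), this factor $K^{-j}$ cancels the factor $K^j$ from (3.3). We obtain
$$E\min_{\pi\in\mathcal P_j}T_j(\pi)\ge(1+o(1))J^{-1/4}w'-Cr_j^{1/4}\sqrt{\ln K}. \tag{3.5}$$

*Step 4: the path.* Start from the diagonal $\pi_0$. Obtain $\pi_{j+1}$ from $\pi_j$ by choosing a maximizing $v$ on every link. Then $\Phi(\pi_{j+1})-\Phi(\pi_j)=T_j(\pi_j)$. The chain $\pi_j$ depends on the noise, but (3.5) applies because it bounds the minimum over all of $\mathcal P_j$. Since $\sum_jr_j^{1/4}\le CJ^{3/4}$,
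$$E\Phi(\pi_{J'})\ge J^{3/4}\big((1-\varepsilon+o(1))w'-C\sqrt{\ln K}\big).$$

For $\pi\in\mathcal P_{J'}$, let $\hat\pi$ be the lattice path bounding the grid cells that lie entirely below $\pi$. The chain $\pi$ crosses at most $2p$ cells, so $\Phi(\pi)-\Phi(\hat\pi)$ has variance at most $2/p$. Since $K^{J'}\le p$, relations (2.1) and (3.3) give
$$g(p)\ge E\Phi(\pi_{J'})-C\sqrt{\ln K}.$$
Divide by $\ln^{3/4}p$, let $p\to\infty$, and then let $\varepsilon\to0$. ∎

**Proof of Proposition 4.**

(a) Rescale $[p]\times[q]$ to the unit square. A diagram becomes a union of $p$ columns of width $1/p$ whose heights $y_1\ge\dots\ge y_p$ are multiples of $1/q$. The expected maximum of $W$ over these sets is $G(p,q)/\sqrt{pq}$.

Round the heights down to multiples of $1/p$. Since $q\ge p$, this maps our diagrams onto the diagrams of the $p\times p$ grid, of which there are at most $4^p$. The rounding changes the $W$-mass by at most $p^{-1}\sum_iA_{i,\lfloor py_i\rfloor}$. Here the $A_{ij}$ are independent copies of $A$, the maximum of the modulus of Brownian motion on $[0,1]$. By Jensen's inequality, the expected maximum of these changes is at most
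$$p^{-1}\ln\big(4^p(Ee^A)^p\big)\le C.$$

(b) Let $H_n$ be the maximum, over lower sets of the square, of the sum of the signs in the set. By the deficiency form of Hall's theorem, a largest matching leaves $H_n$ pluses unpaired. The number of unpaired minuses differs from $H_n$ by the sum of all signs. Hence $EU_n=2EH_n$.

Divide the square into $p^2$ equal cells, and put $\nu=n/p^2\sim n^{2\varepsilon}$. Let $N_a$ be the number of points in the cell $a$, and $Y_a$ the sum of their signs. By the Chernoff bound, outside an event of probability $o(1/n)$,
$$|N_a-\nu|\le\nu^{2/3}\quad\text{for all }a.$$
Since $0\le H_n\le n$, it suffices to estimate $EH_n$ conditionally on such counts, uniformly in them. Expectations below are conditional.

Let $H'$ be the maximum of $Y(L)$ over the diagrams of the grid. Let $H^a$ be the analogue of $H_n$ inside the cell $a$. A lower set splits at most one cell on each diagonal of the grid parallel to $x=y$, and the cells it contains entirely form a diagram. Therefore
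$$H'\le H_n\le H'+2p\max_aH^a.$$
The variable $H^a$ has the law of $H_{N_a}$ and is $\sqrt{2\nu}$-concentrated. By (1.1) and (2.1), for large $n$,
$$2p\,E\max_aH^a\le Cp\sqrt\nu\,(\ln^{3/4}\nu+\sqrt{\ln n})\le C\sqrt n\,(\varepsilon\ln n)^{3/4}.$$

It remains to show that $EH'\sim\sqrt n\,g(p)$. Realize the $Y_a$ as quantile transforms of independent standard normal variables $Z_a$. Tusnády's lemma [5] states that $|Y_a-\sqrt{N_a}Z_a|\le2+Z_a^2/4$. The quantile transform is odd almost everywhere. So the errors $R_a=Y_a-\sqrt\nu Z_a$ are independent and symmetric, and
$$E\max_a|R_a|\le C\nu^{1/6}\ln n=o(\sqrt\nu).$$

Let $\epsilon_a$ be independent fair signs. The function $(b_a)\mapsto E\max_L\sum_{a\in L}b_a\epsilon_a$ is convex and takes the same value at all vertices of the cube $[-1,1]^{p^2}$. By Jensen's inequality, that value is at most $\sqrt{\pi/2}\,G(p,p)$. Conditioning on the $|R_a|$, we obtain
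$$E\max_L(\pm R(L))\le C\,G(p,p)\,E\max_a|R_a|=o(\sqrt\nu\,G(p,p)).$$
Thus $EH'\sim\sqrt\nu\,G(p,p)=\sqrt n\,g(p)$. ∎

**Proof of Proposition 6.**

By symmetry, assume $p\le q$. Both sides of (2.6) are obtained by integrating their values at the indicators of the diagrams $\{f>\lambda\}$ over $0<\lambda<\max f$. It therefore suffices to treat $f=1_L$ for all nonempty diagrams $L$ simultaneously.

Let $a\le a'$ be the numbers of sites of $L$ in the top and bottom rows. Let $b\le b'$ be the numbers in the right and left columns. Then
$$f_S-f_N=(a'-a)/p,\qquad f_W-f_E=(b'-b)/q.$$
Round $b$ down to $b_-$ and $b'$ up to $b_+$ in the set $\{\lfloor kq/p\rfloor:0\le k\le p\}$. Each moves by at most $q/p$.

Let $L_0$ be the union of the first $a$ columns and the first $b_-$ rows, and let $R=(a,a']\times(b_-,b_+]$. Then $L$ is the disjoint union of $L_0$ and a diagram of $R$. Hence
$$Z(L)\le M_\tau:=Z(L_0)+\max\{Z(L'):L'\text{ is a diagram of }R\},$$
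where $\tau=(a,a',b_-,b_+)$ takes at most $(p+1)^4$ values.

Each $M_\tau$ is $\sqrt{pq}$-concentrated. By the definition of $\beta$ and the inequality between the geometric and arithmetic means,
$$\frac{EM_\tau}{\sqrt{pq}}\le\beta(p)\sqrt{\frac{|R|}{pq}}\le\frac{\beta(p)}2\Big(\frac{a'-a}p+\frac{b'-b}q+\frac2p\Big).$$
So (2.6) holds with
$$\xi=\beta(p)/p+\max_\tau|M_\tau-EM_\tau|/\sqrt{pq},$$
and (2.1) gives $E\xi^2\le C\ln(2p)$. ∎

## 4. Exact orders of the risk: examples

Suppose that we observe $\theta+Z$, where $\theta$ is an isotonic matrix with $N$ entries. The least squares estimator is $\hat\theta=\Pi(\theta+Z)$. For a constant $\theta$ the risk $E\|\hat\theta-\theta\|^2$ equals $\delta(n_1,n_2)$, so (2.5) gives its exact asymptotics.

Now let $\theta$ be constant on each of $k$ rectangles $R$ that partition the matrix. We follow the standard reduction of [3, 6]. The difference $\hat\theta-\theta$ is isotonic on every $R$. Writing $\Pi_R$ for the isotonic projection on $R$, we have
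$$\|\hat\theta-\theta\|^2\le\langle Z,\hat\theta-\theta\rangle\le\|\hat\theta-\theta\|\Big(\sum_R\|\Pi_RZ\|^2\Big)^{1/2}.$$
Theorem 5 and the monotonicity of $\delta$ give $E\|\Pi_RZ\|^2\le C\ln^{7/2}(e^3|R|)$. This bound is concave in $|R|\ge1$. Hence
$$E\|\hat\theta-\theta\|^2\le Ck\ln^{7/2}(eN/k), \tag{4.1}$$
which lowers the exponent 8 of [6] to $7/2$.

The order in (4.1) cannot be improved. Divide an $n\times n$ matrix into $k=r^2$ equal squares, and let $\theta=t(i+j)$ on the square with indices $(i,j)$. For fixed $Z$ and large $t$, the separate projections on the squares form an isotonic matrix, which is then $\hat\theta$. By Fatou's lemma and Theorem 5, the lower limit of the risk as $t\to\infty$ is at least
$$k\,\delta(n/r,n/r)\ge ck\ln^{7/2}(eN/k).$$

Our method does not give the numerical value of $\kappa$. It does give explicit relations in which $\kappa$ cancels. For fixed $\alpha\ge1$, as $n\to\infty$,
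$$\frac{\delta(n,\lfloor n^\alpha\rfloor)}{\delta(n,n)}\to\frac{7\alpha-3}4,\qquad\frac{n\,\delta(n,n)}{(EU_n)^2\ln^2n}\to\frac{2\sqrt2}{35}.$$
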